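# Non-Kähler monotone symplectic manifolds in dimension eight, and monotone symplectic manifolds with any fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many closed symplectic 8-manifolds with $[\omega]=c_1$ that are not homotopy equivalent to Fano varieties. Such manifolds were previously known only in dimensions 12 and higher. We also show that every finitely presented group is the fundamental group of infinitely many closed symplectic 16-manifolds with $[\omega]=c_1$. In particular, there are simply connected non-Kähler examples, and the Kollár–Miyaoka–Mori finiteness theorem fails for simply connected monotone symplectic manifolds.

## 1. Introduction

A closed connected symplectic manifold $(M,\omega)$ is *monotone*, or *symplectic Fano*, if $[\omega]=c_1(M)$. If $\omega$ is Kähler, then $M$ is a Fano variety. Fano varieties are simply connected and have finitely many deformation types in each dimension [KMM]. A basic problem is to decide how much of this holds for all monotone symplectic manifolds.

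**Previous results.**

- In dimensions 2 and 4, every monotone symplectic manifold is Fano, by work of Gromov, McDuff, Taubes and Ohta–Ono; see [OO].
- In dimensions 12 and higher there are non-Kähler examples. Fine and Panov [FP1] found them among Reznikov's twistor spaces of hyperbolic manifolds [R]. They have infinite fundamental group and unbounded volume; see [KSZ].
- Fine and Panov [FP2] conjectured that a monotone 6-manifold with a Hamiltonian circle action is diffeomorphic to a Fano threefold. Lindsay and Panov [LP] proved that it is simply connected. Cho [C1, C2] proved the conjecture for semifree actions (see also [KW]), and Charton and Kessler [CK] proved it for GKM actions.

Cho [C1] records that the existence of a non-Kähler example is open in dimensions 6, 8 and 10. To my knowledge it has remained open, and no simply connected non-Kähler example was known in any dimension.

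**New results.** Let $\mathbb F_1$ be the blow-up of $\mathbb{CP}^2$ at a point.

**Theorem A.** *For every sufficiently large $g$ there is a monotone symplectic 8-manifold $M_g$ that is an $(\mathbb F_1\times S^2)$-bundle over the closed surface $\Sigma_g$ of genus $g$. It satisfies $\pi_1(M_g)\cong\pi_1(\Sigma_g)$ and $c_1^4[M_g]\ge 96g$. In particular, $M_g$ is not homotopy equivalent to a Fano variety.*

**Theorem B.** *For every finitely presented group $G$ there are monotone symplectic 16-manifolds with fundamental group $G$ and arbitrarily large Euler characteristic.*

Theorem B is a monotone version of Gompf's realization theorem [G]. Taking products with $S^2$, rotating that factor, and using [KMM], we obtain the following.

**Corollary C.** *In every even dimension $\ge 8$ there are infinitely many homotopy types of monotone symplectic manifolds that are not homotopy types of Fano varieties. In every even dimension $\ge16$ they can be taken simply connected. The same statements hold, in dimensions $\ge10$ and $\ge18$ respectively, for manifolds with an effective semifree Hamiltonian circle action.*

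This settles dimensions 8 and 10. Dimension 6, including the Fine–Panov conjecture, remains open.

**Method.** Consider a Hamiltonian fibration over $\Sigma_g$ with monotone fibre $F$. The base contributes $2-2g$ to $c_1$, and the curvature of the fibration must compensate for this at every point of the fibre. The construction has three steps.

1. A duality argument (§2) reduces this pointwise condition to an inequality for invariant symplectic quasi-states.
2. For $F=\mathbb F_1\times S^2$, every relevant quasi-state is concentrated, as far as the moment map can see, on the central torus (§3).
3. The lantern relation gives a gain of almost $1/2$ on the central torus, per complex dimension of $F$ and per unit of $2g-2$ (§4). Since $3/2>1$, Theorem A follows (§5).

For Theorem B we spend the surplus on surgeries in a product of two such fibrations (§6).

Several ingredients come from earlier work. The link between Hamiltonian curvature and commutator length is studied in [E, LT]. Our duality is in the spirit of Bavard's [Ba]. Symplectic quasi-states, and the special role of the central torus, come from Entov and Polterovich [EP1, EP2]. The reflections in §3 are the symmetric probes of [ABM]. Baykur, Korkmaz and Monden [BKM] used the lantern relation to write powers of a boundary twist with few commutators. Wu [W] recently used flat torus bundles over hyperbolic surfaces to obtain aspherical manifolds with $c_1\cdot[\omega]^{n-1}>0$; those are not monotone.

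## 2. Hamiltonian connections and duality

On a symplectic $2n$-manifold $(F,\omega)$ we use the conventions $\iota_{X_H}\omega=-dH$ and $\{H,K\}\,\omega^n=n\,dH\wedge dK\wedge\omega^{n-1}$. On $\mathbb C$ put $A(\xi)=\pi|\xi|^2$ and $D(a)=\{A<a\}$. The flow of $A$ is $\xi\mapsto e^{2\pi it}\xi$.

Let $\Omega$ be a closed 2-form on an $F$-bundle, symplectic on the fibres. Its restriction $R$ to the $\Omega$-orthogonal complement of the fibres is its *curvature*. We regard $R$ as a 2-form on the base that depends on a point of the fibre. If $\sigma$ is a closed 2-form on the base, then $\Omega+\sigma$ is symplectic exactly when $R+\sigma$ is everywhere nondegenerate.

On a trivial bundle we take $\Omega=\omega+d\alpha$, where $\alpha=\sum H_i\,db_i$ is a 1-form on the base with values in $C^\infty(F)$. Then
$$R(\alpha)=\sum_{i<j}\big(\partial_iH_j-\partial_jH_i+\{H_j,H_i\}\big)\,db_i\wedge db_j .\tag{1}$$
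If $\alpha=H\,dt$ along a loop $t\in\mathbb R/\mathbb Z$, the holonomy is the time-one map of $-H$.

Now assume that $F$ is closed. Let $S$ be a compact connected oriented surface whose boundary circles are positively parametrized by $t\in\mathbb R/\mathbb Z$.

**Definition.** A list $(H_1,\dots,H_k)$ of functions on $F$ *bounds $S$ with cost $c\in\mathbb R$* if there exist

- a form $\alpha$ on $S$ equal to $H_j\,dt$ near the $j$-th boundary circle, and
- a 2-form $\sigma$ supported in the interior of $S$,

such that $R(\alpha)+\sigma\ge0$ and $\int_S\sigma\le c$.

A circle labelled $H$ can be glued to a circle labelled $-H$, and costs add.

**Lemma 2.1.**

(a) *$(H)$ bounds a disc with cost $-\min H$.*

(b) *$(H,-K)$ bounds an annulus with cost $\max(K-H)$.*

(c) *For $\psi\in\mathrm{Ham}(F)$, the list $(H\circ\psi,-H)$ bounds an annulus with cost $0$.*

(d) *If $H_1,\dots,H_k$ Poisson commute and have sum zero, they bound a $k$-holed sphere with cost $0$.*

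*Proof.* Let $\rho(s)$ increase from $0$ to $1$ and be constant near the ends. For (a) take $\alpha=\rho H\,dt$. For (b) take $\alpha=((1-\rho)K+\rho H)\,dt$.

For (c), pull back $\omega+d(H\,dt)$ by $(s,t,p)\mapsto(s,t,\psi_s(p))$. Here $\psi_s$ is a Hamiltonian isotopy from the identity to $\psi$, constant near the ends.

For (d) take $\alpha=\sum_{j<k}H_j\beta_j$. Here $\beta_j$ is a closed 1-form equal to $dt$ near the $j$-th circle, to $-dt$ near the $k$-th, and to zero near the others. ∎

An *invariant quasi-state* is a map $\zeta:C^\infty(F)\to\mathbb R$ such that:

- $\zeta(1)=1$, and $\zeta(H)\ge\zeta(K)$ whenever $H\ge K$;
- $\zeta(sH+tK)=s\zeta(H)+t\zeta(K)$ whenever $\{H,K\}=0$ and $s,t\in\mathbb R$;
- $\zeta(H\circ\psi)=\zeta(H)$ for all $\psi\in\mathrm{Ham}(F)$.

**Proposition 2.2.** *Let $x,L_1,\dots,L_r\in C^\infty(F)$ and $c\in\mathbb R$. Suppose that $\sum_j\zeta(L_j)>c$ for every invariant quasi-state with $\zeta(x)=0$. Then there are $\kappa\in\mathbb R$ and a surface $T$ such that, for every $\lambda>0$, the list $(\lambda L_1,\dots,\lambda L_r,\lambda\kappa x)$ bounds $T$ with cost $-\lambda c$.*

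The point is that $T$ does not depend on $\lambda$.

*Proof.* Call a list $(H_j)$ *fillable* if there is one surface that $(\lambda H_j)$ bounds with cost $0$ for every $\lambda>0$. By Lemma 2.1(a,d), fillability is preserved when we insert or delete a zero entry, replace two commuting entries by their sum, or split an entry into commuting summands. Two fillable lists can be concatenated, by gluing along zero entries.

Let $V$ be the real vector space with a basis of symbols $e_H$, for $H\in C^\infty(F)$. Let $\mathcal C\subset V$ consist of the vectors $\sum t_je_{H_j}$ for which $(t_jH_j)$ is fillable. By the previous paragraph, this condition does not depend on how the vector is written, and $\mathcal C$ is a convex cone. By Lemma 2.1 it contains $e_1$ and
$$e_H-e_K\ \ (H\ge K),\qquad \pm(e_{H\circ\psi}-e_H),\qquad \pm(e_{sH+tK}-se_H-te_K)\ \ (\{H,K\}=0).$$
Also, for every $v\in V$ we have $v+te_1\in\mathcal C$ when $t$ is large.

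Put $\mathcal C'=\mathcal C+\mathbb Re_x$ and $v_0=\sum e_{L_j}$. We claim that $v_0-ce_1\in\mathcal C'$. If $-e_1\in\mathcal C'$, then $\mathcal C'=V$ and the claim holds. Otherwise
$$p(v)=\inf\{t: v+te_1\in\mathcal C'\}$$
is finite and sublinear, with $p(\pm e_1)=\mp1$. By Hahn–Banach there is a linear $\ell\le p$ with $\ell(v_0)=p(v_0)$. Then $\ell\le0$ on $\mathcal C'$ and $\ell(e_1)=-1$. So $\zeta(H)=-\ell(e_H)$ is an invariant quasi-state with $\zeta(x)=0$. Hence $p(v_0)=-\sum\zeta(L_j)<-c$, which proves the claim.

Thus $(L_1,\dots,L_r,\kappa x,-c)$ is fillable for some $\kappa$. Cap the last circle using Lemma 2.1(a). ∎

## 3. Invariant quasi-states on $\mathbb F_1\times S^2$

From now on, $F=\mathbb F_1\times S^2$ is the monotone toric manifold with moment map $\mu=(x,y,z)$ and polytope
$$P=\{-1\le x\le1,\quad y\ge-1,\quad x+y\le1,\quad -1\le z\le1\}.$$
Let $p_0$ be the fixed point over $(-1,-1,-1)$. The standard Darboux chart at $p_0$ has coordinates $(\xi_1,\xi_2,\xi_3)$. With $A_i=A(\xi_i)$, it is given by
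$$(A_1,A_2,A_3)=(1+x,1+y,1+z),\qquad A_1<2,\quad A_1+A_2<3,\quad A_3<2.\tag{2}$$

**Theorem 3.1.** *If $\zeta$ is an invariant quasi-state on $F$ with $\zeta(x)=0$, then $\zeta(f\circ\mu)=f(0)$ for all $f\in C^\infty(P)$.*

The functional $f\mapsto\zeta(f\circ\mu)$ is linear and positive, so it is given by a probability measure $\nu$ on $P$. We must show that $\nu=\delta_0$.

### Step 1. Reduction to rays

The measure $\nu$ is invariant under the following reflections, each on the indicated subset of $P$.

| | Subset | Image of $(x,y,z)$ | Group action inducing it |
|---|---|---|---|
| $s_1$ | $P$ | $(x,-x-y,z)$ | $U(2)$ on $\mathbb F_1$ |
| $s_2$ | $P$ | $(x,y,-z)$ | $SO(3)$ on $S^2$ |
| $s_3$ | $y<0$ | $(-x,y,z)$ | $SO(3)$ on the first factor of $S^2\times D(1)\times S^2$ |
| $s_4$ | $y>0$ | $(-x-y,y,z)$ | $U(2)$ on the first factor of $(\text{4-ball})\times S^2$ |
| $s_5$ | $x+z<0$, $x+y+z<0$ | $(z,y,x)$ | $U(2)$ on $(\xi_1,\xi_3)$ |

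In each case a compact connected group acts in a Hamiltonian way on the preimage of the subset. After cutting off, each group element agrees with an element of $\mathrm{Ham}(F)$ on any given compact invariant set. This gives the invariance.

Let $\nu'$ be the projection of $\nu$ to the $(x,y)$-plane. Consider the four rays
$$R_1=\{(s,0)\},\quad R_2=\{(s,-s)\},\quad R_3=\{(-s,-s)\},\quad R_4=\{(-s,2s)\},\qquad 0<s\le1 .$$
The maps $s_1,s_3,s_1$ carry $R_1\to R_2\to R_3\to R_4$, preserving $s$ and $z$. So all four rays have the same mass, and $\int_{R_1}x\,d\nu'=\frac12\int_{R_4}y\,d\nu'$.

By $s_3$ we have $\int_{y<0}x\,d\nu'=0$. By $s_4$ we have $\int_{y>0}x\,d\nu'=-\frac12\int_{y>0}y\,d\nu'$. Therefore
$$0=\zeta(x)=-\tfrac12\int_{\{y>0\}\setminus R_4}y\,d\nu'-\int_{\{y=0,\ x<0\}}|x|\,d\nu' .$$
Thus on $\{y\ge0\}$ the measure $\nu'$ is concentrated on $\mathcal R=\{0\}\cup R_1\cup\dots\cup R_4$. By $s_1$ the same holds on $\{x+y\le0\}$. The remaining region $\{y<0<x+y\}$ is carried by $s_3$ into $\{x+y\le0\}\setminus\mathcal R$. So $\nu'$ is concentrated on $\mathcal R$.

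Next, $s_5$ sends a nonzero point $(-s,-s,z)$, with $s\ge0\ge z$, to $(z,-s,-s)$. This lies over $\mathcal R$ only if $z=-s$. Using $s_2$, we see that $|z|=s$ almost everywhere over $R_3\cup\{0\}$, and hence over all of $\mathcal R$. In particular,
$$\nu|_{\{y=0\}}\ \text{ is concentrated on }\ \{(s,0,\pm s):0\le s\le1\}.\tag{3}$$

Vertices of $P$ have mass zero. Indeed, for any $k$, a small enough neighbourhood of a fixed point has $k$ disjoint Hamiltonian images, so its vertex has mass at most $1/k$. It therefore remains to prove that
$$m:=\nu\{(s,0,-s):0<s<1\}=0 .$$

### Step 2. A set function on a ball minus a line

By (2), the level $y=0$ of the chart is $\mathcal D\times S^1$. Here $\mathcal D=D(2)\times D(2)$ has coordinates $(\xi_1,\xi_3)$, and $S^1$ is the circle $A_2=1$. For compact $K\subset\mathcal D$ define
$$\tau(K)=\inf\{\zeta(H): H\ge0,\ H\ge1\text{ on }K\times S^1\}.$$
This function is monotone in $K$. It is invariant under $\mathrm{Ham}_c(\mathcal D)$, because a compactly supported Hamiltonian on $\mathcal D$ extends to $F$ after multiplication by a cutoff in $y$.

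If $K\times S^1=\mu^{-1}(K_0)$, then $\tau(K)=\nu(K_0)$. To see this, note that for any admissible $H$ and any $\epsilon>0$, the function $H+\epsilon$ dominates an admissible function of $\mu$.

Suppose $f_1,f_2\in C_c^\infty(\mathcal D)$ commute, take values in $[0,1]$, and equal $1$ on $K_1,K_2$ respectively. Then
$$\tau(K_1)+\tau(K_2)\le\tau(\operatorname{supp}f_1\cup\operatorname{supp}f_2)+\tau(\operatorname{supp}f_1\cap\operatorname{supp}f_2).\tag{4}$$
Indeed, let $\chi(y)\in[0,1]$ be a bump function with $\chi(0)=1$. Then
$$\zeta(\chi f_1)+\zeta(\chi f_2)=\zeta\big(\chi(f_1+f_2-f_1f_2)\big)+\zeta(\chi f_1f_2),$$
and (4) follows on shrinking the support of $\chi$.

Put
$$B=\{w\in\mathbb C^2:A(w_1)+A(w_2)<2\},\qquad B^\circ=B\setminus\{w_2=0\}.$$
Embed $B^\circ$ symplectically in $\mathcal D$ by
$$\xi_3=w_1,\qquad A(\xi_1)=2-A(w_2),\qquad \arg\xi_1=-\arg w_2.$$
The image is $\{z<x<1\}$. From (3) we get three facts.

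(i) We have $\tau(K)\le m$ for all compact $K\subset B^\circ$.

(ii) The sets $T_\delta=\{\delta\le A(w_1)=A(w_2)\le1-\delta\}$ satisfy $\tau(T_\delta)\to m$ as $\delta\to0$.

(iii) If $K\subset\{w_2\in\Theta\}$ for a smooth closed disc $\Theta\subset D(1)\setminus\{0\}$, then $\tau(K)=0$.

For (iii), note that $\Theta$ corresponds to a disc of area less than $1$ in the $\xi_1$-plane. That disc can be moved by $\mathrm{Ham}_c(D(2))$ into $\{x<0\}$, where (3) leaves no mass.

We will prove that $2\tau(T_\delta)\le m$. By (ii), this gives $m=0$.

### Step 3. A family of embeddings

Fix $\delta\in(0,\frac12)$ and $b\in(1-\delta,1)$. Normalize $dd^c$ so that $dd^c\log(1+|u|^2)$ has area $1$ on $\mathbb C$. Let $\varphi_0(u)=b\log(\epsilon^2+|u|^2)$, so that $\eta=dd^c\varphi_0$ has total area $b$.

Choose $\epsilon$ so small that $D_0=\{|u|\le\frac14\}$ has $\eta$-area greater than $1-\delta$. Then $D_1=\{|u-1|\le\frac14\}$ has $\eta$-area less than $\delta$.

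Let $w:(\mathbb C,\eta)\to D(b)$ be the radial symplectomorphism, and put
$$e^0=w\times w,\qquad T=(e^0)^{-1}(T_\delta).$$
Choose a compactly supported Hamiltonian isotopy $\psi_t$ of $(\mathbb C,\eta)$ with
$$\psi_0=\mathrm{id},\qquad \psi_1(0)=1,\qquad \psi_1(\{A\circ w<\delta\})\supset D_1 .$$
Let $U\subset\mathbb C^2$ be the square of a bounded round open disc centred at $0$ that contains $D_0$ and the support of $\psi_t$. Give $U$ the form $\eta\oplus\eta$. Write $C_0=\{u_2=0\}$ and $\varsigma(u_1,u_2)=(u_2,u_1)$.

**Lemma 3.2.** *Fix a compact subset of the complex affine group $\mathrm{Aff}(\mathbb C^2)$ containing $\mathrm{id}$ and $\varsigma$. For $g$ in a neighbourhood of it, there is a smooth family of symplectic embeddings $e_g:U\to B$ with*
$$e_g^{-1}\{w_2=0\}=U\cap g^{-1}(C_0),\qquad e_{\mathrm{id}}=e^0,\qquad e_\varsigma=e^0\circ\varsigma .$$

*Proof.* Put $\varphi=\varphi_0(u_1)+\varphi_0(u_2)$ and $\varphi_\infty=2\log(1+|u|^2)-K$. Let $\varphi_g$ be the regularized maximum [D, I.5.18] of $\varphi\circ g^{-1}$ and $\varphi_\infty$. It is smooth and strictly plurisubharmonic. For a large constant $K$, it equals $\varphi\circ g^{-1}$ on $g(U)$. Since $2b<2$, it equals $\varphi_\infty$ outside a fixed compact set.

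Put $\beta=d^c(\varphi_\infty-\varphi_g)$ and $\omega_t=dd^c\varphi_g+t\,d\beta$ for $0\le t\le1$. These forms are Kähler. There is a unique function, real-linear in $u_2$, whose differential along $C_0$ agrees with $\beta$ on the $\omega_t$-orthogonal complement of $TC_0$. Multiply it by a fixed cutoff in $|u_2|$ and call the result $k_t$.

The vector field defined by $\iota_{v_t}\omega_t=dk_t-\beta$ is compactly supported and tangent to $C_0$. By Moser's argument, its time-one map is a symplectomorphism
$$\Phi_g:(\mathbb C^2,dd^c\varphi_g)\to(\mathbb C^2,dd^c\varphi_\infty)$$
preserving $C_0$. The target is symplectomorphic to $B$ by a radial map $\iota$. Set $e_g=\iota\circ\Phi_g\circ g$.

For $g=\mathrm{id}$ all data are torus invariant. So $k_t=0$, and the flow of $v_t$ preserves the arguments of both coordinates. Hence $e_{\mathrm{id}}$ is equivariant and preserves arguments and moment maps, which means $e_{\mathrm{id}}=e^0$. Finally, $\varphi\circ\varsigma=\varphi$ gives $\Phi_\varsigma=\Phi_{\mathrm{id}}$. ∎

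We will use the following principle. *If $j_t:U\to B$ is a path of symplectic embeddings, $K\subset U$ is compact, and $j_t(K)\subset B^\circ$ for all $t$, then $\tau(j_tK)$ is constant.* Indeed, the velocity field is Hamiltonian because $U$ is simply connected, and its Hamiltonian can be cut off near $j_t(K)$.

### Step 4. Two copies of $T_\delta$

Join $C_0$ to $C_*=\{u_1+u_2=1\}$ by the path of complex lines
$$\{u_2=\psi_t(0)\}_{0\le t\le1}\quad\text{followed by}\quad\{u_2+tu_1=1\}_{0\le t\le1}.\tag{5}$$
The map $g\mapsto g^{-1}(C_0)$ is a fibre bundle over the space of lines, with connected fibres. Fix $g_*$ over $C_*$. Then (5) lifts to a path from $\mathrm{id}$ to $g_*$, and its image under $\varsigma$ lifts to a path from $\varsigma$ to $g_*$. Apply Lemma 3.2 to the union of these two paths, and write $e_*=e_{g_*}$. Define
$$T_1=(\mathrm{id}\times\psi_1)T,\qquad T_2=\varsigma T_1,\qquad K_*=D_0\times D_0 .$$

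The set $(\mathrm{id}\times\psi_t)T$ misses $\{u_2=\psi_t(0)\}$. On $T_1$ we have $|u_1|\le\frac14<|u_2-1|$, so $T_1$ misses every line $\{u_2+tu_1=1\}$. Apply the principle to this path and to its image under $\varsigma$. Since $\varsigma T=T$, we obtain
$$\tau(e_*T_1)=\tau(e_*T_2)=\tau(T_\delta).$$

Likewise, $K_*$ misses every line $\{u_2+tu_1=1\}$, and $D_0\times\psi_t\psi_1^{-1}D_0$ misses $\{u_2=\psi_t(0)\}$. By the principle and (iii),
$$\tau(e_*K_*)=\tau\big(e^0(D_0\times\psi_1^{-1}D_0)\big)=0 .$$

Choose $f\in C_c^\infty(\operatorname{int}D_0)$ equal to $1$ on $\{A\circ w\le1-\delta\}$. Choose $\chi\in C_c^\infty(U\setminus C_*)$ equal to $1$ near $K_*\cup T_1\cup T_2$. Take both with values in $[0,1]$, and put $f_i=\chi\cdot f(u_i)$.

Then $f_i=1$ on $T_i$. The supports of $f_1$ and $f_2$ meet only in $K_*$. Near $K_*$ the two functions depend on different variables, so they commute everywhere. Push them forward by $e_*$ and apply (4) and (i):
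$$2\tau(T_\delta)\le m+0 .$$
Hence $m=0$, which proves Theorem 3.1. ∎

## 4. The lantern relation

For odd $N\ge1$, let $S_N$ be the surface of genus $(N-1)/2$ with seven boundary circles. We first work with a disc as the fibre.

**Lemma 4.1.** *There is a constant $C$ with the following property. For every small $\epsilon>0$, with $a=\frac32-\epsilon$, there are $h_1,\dots,h_7\in C_c^\infty(D(a))$ such that:*

(a) *$h_j=\bar h_j\circ A\circ\psi_j$ for some smooth $\bar h_j$ and some $\psi_j\in\mathrm{Ham}_c(D(a))$, and $\sum_j\bar h_j(1)\ge\frac12-3\epsilon$.*

(b) *For every odd $N$ there is a $C_c^\infty(D(a))$-valued 1-form $\alpha$ on $S_N$, equal to $-Nh_j\,dt$ near the $j$-th boundary circle, with $|R(\alpha)|\le\sigma$. Here $\sigma$ is a 2-form supported in the interior of $S_N$ with $\int\sigma\le C\epsilon N$.*

*Proof.* Let $Q$ be a disc with three holes, with an area form $\omega_Q$ of total area $1$. The lantern relation [FM, §5.1] involves seven curves. Three of them enclose two holes each. The other four are parallel to the boundary circles.

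Choose annuli around these curves, with coordinates $(p,\theta)$ such that $\omega_Q=dp\wedge d\theta$, $\theta\in\mathbb R/\mathbb Z$, and $p$ increases outwards from $0$. Take each of the last four annuli disjoint from all the others. Let $f_j$ be the Dehn twist
$$(p,\theta)\mapsto(p,\theta-\epsilon_j\vartheta_j(p)),$$
where $\vartheta_j$ decreases from $1$ to $0$, and $\epsilon_j=-1$ for $j\le3$ while $\epsilon_j=1$ for $j\ge4$.

For a suitable numbering, the lantern relation says that $f_0=(f_1\cdots f_7)^{-1}$ is isotopic to the identity with support in $\operatorname{int}Q$. By Moser's theorem the isotopy can be taken area preserving. Since $Q$ is planar, a closed 1-form vanishing near $\partial Q$ is exact. So $f_0$ is the time-one map of a Hamiltonian $-G_t$ that is locally constant near $\partial Q$ and zero near the outer circle. We may take $G_t$ periodic in $t$. Put $C=\max|G|$. Nothing so far depends on $\epsilon$.

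Embed $(Q,\epsilon\omega_Q)$ symplectically in $D(a)$ so that each hole has area $\frac12-\epsilon$. Extend the $f_j$ by the identity. Then $f_0$ is the time-one map of $-\epsilon G_t$, extended by constants.

Let $a_j$ be the area of the disc inside the $j$-th annulus. Choose $\psi_j\in\mathrm{Ham}_c(D(a))$ with $A\circ\psi_j=a_j+\epsilon p$ on that annulus. Let $\bar h_j$ have derivative $-\epsilon_j$ on $[0,a_j]$, have derivative $-\epsilon_j\vartheta_j(p)$ at $a_j+\epsilon p$, and vanish beyond the annulus. The time-one map of $h_j=\bar h_j\circ A\circ\psi_j$ is $f_j$, because the inner disc makes a full turn.

For the outer curve we have $a_j\ge\frac32-3\epsilon$, so $\bar h_j(1)\ge\frac12-3\epsilon$. Every other $\bar h_j$ is supported in $[0,1-\epsilon]$. This proves (a).

For (b), let $\mathcal G=\mathrm{Ham}_c(D(a))$. Over a four-holed sphere, take the flat $\mathcal G$-bundle with boundary holonomies
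$$f_0,\qquad f_1,\qquad f_2,\qquad f_3f_4f_5f_6f_7.$$
Pass to the cyclic cover of odd degree $N$ that sends the four boundary loops to $0,1,1,-2\in\mathbb Z/N$. This cover has genus $(N-1)/2$. It has $N$ boundary circles with holonomy $f_0$, and three more with holonomies $f_1^N$, $f_2^N$ and $(f_3\cdots f_7)^N$.

The maps $f_3,\dots,f_7$ commute. So we can attach a flat bundle over a six-holed sphere to the last circle, replacing it by five circles with holonomies $f_3^N,\dots,f_7^N$.

The group $\mathcal G$ is connected and simply connected, by the theorems of Smale [S] and Moser. By connectedness the bundle is trivial. The flat connection is then given by a $C_c^\infty(D(a))$-valued form $\alpha$. Its curvature is fibrewise constant and compactly supported, so it vanishes.

Two connections over a circle with conjugate holonomies differ by a gauge transformation $S^1\to\mathcal G$, and this extends over a collar to the identity. We may therefore assume that $\alpha=-Nh_j\,dt$ near seven of the circles, and that $\alpha=\epsilon G_t\,dt$ near the other $N$.

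Fill each of those $N$ circles with a disc, cutting $\alpha$ off radially. By (1), each disc contributes at most $C\epsilon$ to $\int\sigma$. ∎

We now run this connection in all three coordinate directions of $F$ at once, over the same surface.

**Proposition 4.2.** *There are $L_1,\dots,L_7\in C^\infty(F)$ such that:*

(a) *$\sum_j\zeta(L_j)>\frac75$ for every invariant quasi-state with $\zeta(x)=0$.*

(b) *For every odd $N$, the list $(-NL_1,\dots,-NL_7)$ bounds $S_N$ with cost $N/10$.*

*Proof.* Apply Lemma 4.1 with $\epsilon$ so small that $9\epsilon<\frac1{10}$ and $(3C+8)\epsilon<\frac1{10}$. Fix $a'\in(a,\frac32)$. Let $\lambda:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,a]$, positive on $[0,a')$, and zero on $[a',\infty)$. Let $\chi:[0,\infty)\to[0,1]$ be a cutoff equal to $1$ on $[0,a]$ and supported in $[0,a')$.

For $h\in C_c^\infty(D(a))$ and $0<s\le1$, put $h^s(\xi)=s\,h(\xi/\sqrt s)$. This rescaling preserves brackets: $\{h^s,k^s\}=\{h,k\}^s$. Define
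$$E_\chi h=\chi(A_2)\,h^{\lambda(A_2)}(\xi_1)+\chi(A_1)\,h^{\lambda(A_1)}(\xi_2)+h(\xi_3).$$
The first two terms are compactly supported in $D(\frac32)\times D(\frac32)$, which lies in $\mathbb F_1$ by (2). So $E_\chi h\in C^\infty(F)$.

Terms of different types commute, even for different functions $h$. This is clear when one of them is the third term. The supports of the first two meet only where $A_1,A_2<a$, and there they depend on different variables.

(a) Each of the three terms of $E_\chi h_j$ is $\mathrm{Ham}(F)$-conjugate to the corresponding term of $E_\chi(\bar h_j\circ A)$. For the first term, let $k_t$ generate $\psi_j$, and use the flow of $\tilde\chi(A_2)\,k_t^{\lambda(A_2)}(\xi_1)$. Here $\tilde\chi$ is a cutoff of the same kind, equal to $1$ near $\operatorname{supp}\chi$. This flow preserves $A_2$, and where $\chi(A_2)\neq0$ it acts on $\xi_1$ by the rescaled isotopy. The second term is symmetric, and the third is immediate.

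Each term of $E_\chi(\bar h_j\circ A)$ is a function of $\mu$ with value $\bar h_j(1)$ at the origin. By Theorem 3.1,
$$\sum_j\zeta(E_\chi h_j)=3\sum_j\bar h_j(1)\ge\tfrac32-9\epsilon>\tfrac75$$
for every choice of $\chi$.

(b) Let $\alpha$ be as in Lemma 4.1(b). Let $\mathfrak b$ be the bracket term of $R(\alpha)$ in (1); it vanishes near $\partial S_N$. Then
$$R(E_\chi\alpha)=E_\chi R(\alpha)+(\chi^2-\chi)(A_2)\,\mathfrak b^{\lambda(A_2)}(\xi_1)+(\chi^2-\chi)(A_1)\,\mathfrak b^{\lambda(A_1)}(\xi_2).$$
The first term is at least $-3\sigma$. As the set $\{\chi=1\}$ exhausts $[0,a')$, the other two terms tend uniformly to zero, because $\lambda(a')=0$. So, for suitable $\chi$ depending on $N$, the list $(-NE_\chi h_j)$ bounds $S_N$ with cost $(3C+1)\epsilon N$.

For the same reason, the functions $E_\chi h_j$ converge uniformly. Fix $\chi_0$ such that $|E_\chi h_j-E_{\chi_0}h_j|\le\epsilon$ for all $j$ and all $\chi\ge\chi_0$. Set $L_j=E_{\chi_0}h_j$. By Lemma 2.1(b), changing the seven boundary values to $-NL_j$ costs at most $7\epsilon N$. ∎

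**Corollary 4.3.** *For every sufficiently large $g$ there is an integer $k$ such that $(kx)$ bounds the surface of genus $g$ with one boundary circle, with cost $-\frac52g$.*

*Proof.* Apply Proposition 2.2 with $c=\frac75$ and $\lambda=N$. Glue $T$ to $S_N$ along seven circles. The result has genus
$$g=\tfrac{N-1}2+\operatorname{genus}(T)+6,$$
and one boundary circle, labelled $N\kappa x$. Its cost is $-\frac{13}{10}N$.

Since $|x|\le1$, replacing $N\kappa$ by the nearest integer costs at most $1$. The total cost is $-\frac{13}5g+O(1)$. ∎

## 5. Proof of Theorem A

Take $S,\alpha,\sigma,k$ from Corollary 4.3, and write $\Sigma_g=S\cup D$ with $D$ a disc. Let $\phi^t$ be the circle action generated by $x$. Form $M_g$ by gluing $S\times F$ to $D\times F$ along collars, using
$$(t,p)\mapsto(t,\phi^{kt}(p)).$$
This map pulls $\omega$ back to $\omega+d(kx\,dt)$. So the form $\omega+d\alpha$ over $S$ and the form $\omega$ over $D$ glue to a closed form $\Omega$.

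We claim that
$$[\Omega]=c_1(T^{\mathrm{vert}}M_g).\tag{6}$$
The space $H_2(M_g;\mathbb R)$ is spanned by $H_2(F;\mathbb R)$ and the section through the fixed point $p_0$. The two classes agree on $F$, since $F$ is monotone.

By Stokes' theorem, $\Omega$ has integral $k\,x(p_0)=-k$ over the section. The weights of $\phi^t$ at $p_0$ are $(1,0,0)$. So a section of $\det T^{\mathrm{vert}}$ that is constant over $D$ equals $e^{-2\pi ikt}$ along $\partial S$. The degree is therefore also $-k$, which proves (6).

We have $\int\sigma\le-\frac52g$. Choose a positive area form $\sigma_+$ on $\Sigma_g$ with $\int(\sigma+\sigma_+)=2-2g$, and put
$$\omega_M=\Omega+\sigma+\sigma_+ .$$
Since $R+\sigma+\sigma_+>0$, this form is symplectic, and its horizontal bundle is the pullback of the oriented bundle $T\Sigma_g$. By (6),
$$c_1(M_g)=c_1(T^{\mathrm{vert}}M_g)+c_1(T\Sigma_g)=[\omega_M].$$

The fibre is simply connected, so $\pi_1(M_g)\cong\pi_1(\Sigma_g)$. Finally, $\int_F\omega^3=48$ and $\int\sigma_+\ge g/2$. Hence
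$$\int_{M_g}\omega_M^4=4\int(R+\sigma+\sigma_+)\wedge\omega^3\ge96g .\qquad ∎$$

## 6. Proof of Theorem B

We take a product of two fibrations as in §5. We then insert Lefschetz singularities in the base to kill loops, as in [ABKP].

Connections on complex line bundles are unitary. They are normalized so that the curvature $\operatorname{curv}\nabla$ represents $c_1$, and so that $\operatorname{curv}(\nabla+\beta)=\operatorname{curv}\nabla+d\beta$ for a real 1-form $\beta$.

### 6.1. Pieces that kill a loop

A *block* is a compact connected oriented surface with one boundary circle. A *marked curve* in a block $Z$ is a pair $(Y,\gamma)$, where $Y\subset\operatorname{int}Z$ is a compact connected subsurface of genus at least $3$, and $\gamma\subset Y$ is a simple closed curve that does not separate $Y$.

**Lemma 6.1.** *There is a block $Z_0$ of genus at least $3$ with the following property. Let $(Y,\gamma)$ be a marked curve in a block $Z$, and let $\nabla$ be a connection on $TZ$ with positive curvature. Then there is $K>0$ such that, for every area form $\rho$ on $Z_0$ of total area at least $K$, there exist:*

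(a) *a Lefschetz fibration $\pi:W\to Z_0$ with fibre $Z$ and a single vanishing cycle $\gamma$, identified with the product near $\partial W$ and on $Z_0\times(Z\setminus Y)$;*

(b) *a line bundle with connection $(\mathcal L,\nabla_W)$ on $W$, equal to $(TZ,\nabla)$ near $\partial W$.*

*Moreover, $\pi^*\rho+\operatorname{curv}\nabla_W$ is symplectic, and the evident isomorphism $\det TW\cong\pi^*TZ_0\otimes\mathcal L$ near $\partial W$ extends over $W$.*

*Proof.* The curve $\gamma$ is nonseparating in some genus 3 block inside $Y$. The mapping class group of a genus 3 block is perfect [H]. So the inverse twist about $\gamma$ is a product of $g_0$ commutators supported in $Y$, for a universal $g_0\ge3$. Let $Z_0$ have genus $g_0$. This relation defines $W$.

The rest is the Thurston–Gompf argument [GS, Theorem 10.2.18], applied to connections. Choose an almost complex structure $J$ on $W$ that makes $\pi$ holomorphic, is a product near $\partial W$, and is standard near the critical point. Put $\mathcal L=\det TW\otimes\pi^*(TZ_0)^{-1}$.

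Choose a connection on $\mathcal L$ that equals $\nabla$ near $\partial W$ and has Kähler curvature near the critical point. Its curvature has integral $\int_Z\operatorname{curv}\nabla>0$ over every fibre.

The smooth part of every fibre is connected. So, for any given fibre, we can make the curvature positive on it and on nearby fibres by adding a 1-form. This form can be chosen to vanish near the critical point and near $Z_0\times\partial Z$, and to be zero for fibres near $\partial Z_0$. Patch these 1-forms with a partition of unity on $Z_0$. The resulting connection $\nabla_W$ has curvature taming $J$ on $\ker d\pi$.

Fix an area form $\rho_0$ of area $1$ on $Z_0$. By compactness, $t\,\pi^*\rho_0+\operatorname{curv}\nabla_W$ tames $J$ for all $t$ beyond some $K$. By Moser's theorem, any $\rho$ of area $t$ is diffeomorphic to $t\rho_0$. Compose $\pi$ with that diffeomorphism. ∎

The *standard list* of a block of genus $g\ge3$ consists of $2g$ standard generating curves, each with $Y$ the complement of a collar. Killing these curves kills the fundamental group of the block.

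**Lemma 6.2.** *For every finitely presented group $G$ there is a block $Z_G$ with a nonempty finite list of marked curves $(Y_\ell,\gamma_\ell)$ such that $\pi_1(Z_G)/\langle\langle\gamma_\ell\rangle\rangle\cong G$. The loop $\partial Z_G$ and all the groups $\pi_1(Y_\ell)$ have trivial image in this quotient.*

*Proof.* By adding generators, we can choose a presentation, with at least one generator, in which no relator uses a generator twice. Take a handlebody with one handle for each generator. Each relator is then represented by a simple closed curve on the boundary surface.

Remove a small disc from that surface. Killing the meridians and the relator curves gives $G$, and it kills the boundary loop.

For each of these curves $d$, attach three handles to the surface next to $d$. Let $Y_d$ be an annular neighbourhood of $d$ together with its three handles. Then $\pi_1(Y_d)$ is normally generated by seven curves that do not separate $Y_d$: six standard curves on the handles, and a band sum of $d$ with one of them. These curves, for all $d$, form the list. ∎

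### 6.2. A surface with spare curvature

For a block $Z$, let $Z^-$ be the complement of an open collar. All marked curves are taken in $Z^-$. We use three kinds of blocks.

*Active blocks.* Fix $g\ge3$ and $S,\alpha,\sigma,k$ from Corollary 4.3. Choose a connection $\nabla$ on $TS$ with $\operatorname{curv}\nabla>\sigma$ and total curvature $-2g-1$. Let $\chi$ be a cutoff supported in $\operatorname{int}S$ and equal to $1$ near $S^-$.

Choose a 1-form $\beta$ on $S$ such that $d\beta$ is nonnegative, is positive on $\operatorname{supp}\chi$, vanishes near $\partial S$, and has integral $1$. Fix $\Lambda>0$ so large that
$$\operatorname{curv}\nabla+\Lambda\,d\beta+R\big((1-s\chi)\alpha\big)>0\qquad\text{for }0\le s\le1.\tag{7}$$
In particular, $\nabla+\Lambda\beta$ has positive curvature on $S^-$.

*The group block.* Give $TZ_G$ a connection of positive curvature.

*Base blocks.* Give $TZ_0^-$ a connection of positive curvature.

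Now choose one constant $K$ for which Lemma 6.1 applies to $(S^-,\nabla+\Lambda\beta)$, to $Z_G^-$ and to $Z_0^-$, for all curves in their standard lists and in the list of Lemma 6.2. Then extend the connection from $Z_0^-$ to $Z_0$ so that its curvature is positive with integral at least $K$.

Let $n$ be the greatest length of these lists, and fix an integer
$$q>\max(2n,\,4\Lambda n).$$
Let $\Sigma$ be the closed surface obtained from a holed sphere $\Sigma_0$ by attaching $q$ base blocks, one group block and $m$ active blocks. Number the blocks $Z_1,Z_2,\dots$ in this order. The integer $m$ will be large.

Define an $F$-bundle $E\to\Sigma$ with a closed form $\Omega$ as in §5. Use $\omega+d\alpha$ over each active block and $\omega$ elsewhere.

Extend the connections on the blocks to a connection $\nabla$ on $T\Sigma$. Its total curvature is the Euler characteristic of $\Sigma$, so its curvature over $\Sigma_0$ has integral $m-C'$, with $C'$ independent of $m$. Fix a nonnegative bump form $\varpi$ of integral $1$ in $\operatorname{int}\Sigma_0$. For large $m$ we can choose the extension so that $\operatorname{curv}\nabla$ is positive on $\Sigma_0$ and at least $\frac m2\varpi$ there.

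Call a pair $(\nabla,\Omega)$ *positive* if $\operatorname{curv}\nabla+R>0$ at every point of $E$. The pair just constructed is positive.

Let $I$ be a set of active blocks with $\Lambda|I|<m/2$. For $j\in I$, extend $\beta$ from $Z_j$ to a form $\beta_j$ on $\Sigma$ that vanishes near the other blocks and has $d\beta_j=-\varpi$ on $\Sigma_0$. Deform $(\nabla,\Omega)$ in two stages:

1. gradually add $\Lambda\sum_{j\in I}\beta_j$ to $\nabla$;
2. gradually replace $\alpha$ by $(1-\chi)\alpha$ on each block in $I$.

By (7), this gives a smooth path of positive pairs
$$(\nabla^I_r,\Omega^I_r),\qquad 0\le r\le1.\tag{8}$$
The path is constant near the base blocks and the group block. At $r=1$ it equals $(\nabla+\Lambda\beta,\ \omega)$ near $Z_j^-$ for each $j\in I$.

### 6.3. The base four-manifold

In $\Sigma\times\Sigma$, give the group block of the second factor the list from Lemma 6.2. Give every other block of either factor its standard list.

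For the $\ell$-th marked curve in the block $Z_j$, let $i\in\{1,\dots,q\}$ satisfy $i\equiv j+\ell\pmod q$.

- If the curve lies in the second factor, replace $Z_i\times Z_j^-$ by the piece $W$ of Lemma 6.1, with $\rho=\operatorname{curv}\nabla|_{Z_i}$.
- If it lies in the first factor, replace $Z_j^-\times Z_i$ in the same way.

These regions are disjoint. An overlap would force either $\ell\equiv\ell'$ for distinct $\ell,\ell'$, or $\ell+\ell'\equiv0\pmod q$. Both are impossible because $q>2n$. Call the resulting closed 4-manifold $X$.

**Lemma 6.3.** $\pi_1(X)\cong G$.

*Proof.* The manifold $X$ is obtained from $(\Sigma_0\times\Sigma)\cup(\Sigma\times\Sigma_0)$ by attaching one piece for each pair of blocks. Each piece is a product or a Lefschetz fibration, and it is attached along its whole connected boundary. That boundary contains a fibre and a section, so it carries the fundamental group of the piece.

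By van Kampen's theorem, $\pi_1(X)$ is therefore generated by the loops in $\Sigma\times\{*\}$ and $\{*\}\times\Sigma$, where $*\in\Sigma_0$. Every listed curve is freely homotopic to a vanishing cycle. So the first surface group dies, and the second factors through $G$. This gives a surjection $G\to\pi_1(X)$.

Conversely, pull back the corresponding principal $G$-bundle from the second factor. It extends over every inserted piece. If the fibre of the piece lies in the first factor, we pull the bundle back from the base of the piece. If the fibre lies in the second factor, we use that the bundle is trivial over $Y$ and that the piece is a product away from $Y$.

We obtain a homomorphism $\pi_1(X)\to G$ whose composite with $G\to\pi_1(X)$ is the identity. ∎

### 6.4. The monotone form

Let $I_i$ be the set of active blocks having a marked curve assigned to the base block $Z_i$. Then $|I_i|\le n(m/q+1)$. So $\Lambda|I_i|<m/2$ for large $m$, and the path (8) is defined for each $I_i$.

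Choose $r:\Sigma\to[0,1]$ equal to $1$ near the base blocks. Take it supported in small disjoint neighbourhoods of them on which all these paths are constant.

Pull back $T\Sigma$ and $E$ from the second factor of $\Sigma\times\Sigma$, obtaining $\mathcal L_2$ and $E_2$. We give them a connection $\nabla_2$ and a closed form $\Omega_2$. Over $\{b\}\times\Sigma$, use the pair (8) for $I_i$ with parameter $r(b)$ if $b$ is in the neighbourhood of $Z_i$, and use $(\nabla,\Omega)$ otherwise. Precisely, we substitute $r(b)$ in the 1-forms that define the path, before taking exterior derivatives. Define $(\mathcal L_1,\nabla_1,E_1,\Omega_1)$ symmetrically.

Near a removed region $Z_i\times Z_j^-$, both $\Omega_1$ and $\Omega_2$ equal $\omega$, and the connections are those used in Lemma 6.1. Extend $E_1$ and $E_2$ trivially over $W$. Extend $(\mathcal L_1,\nabla_1)$ by pullback from $Z_i$, and $(\mathcal L_2,\nabla_2)$ by $(\mathcal L,\nabla_W)$. Treat the regions $Z_j^-\times Z_i$ symmetrically.

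On the closed 16-manifold $M=E_1\times_XE_2$, put
$$\omega_M=\Omega_1+\Omega_2+\operatorname{curv}\nabla_1+\operatorname{curv}\nabla_2 .$$

*Nondegeneracy.* Over the inserted pieces this follows from Lemma 6.1. Elsewhere, (1) shows that the horizontal part of $\omega_M$ is
$$\rho_1+\rho_2+dr_1\wedge\dot a_2+dr_2\wedge\dot a_1 .\tag{9}$$
Here $r_k$ is the function $r$ on the $k$-th factor, and $\rho_k$ is a positive 2-form in the directions of that factor. The 1-form $\dot a_k$, also in those directions, is the derivative of the path (8).

The form $\dot a_1$ vanishes wherever $dr_1\ne0$. So the square of (9) is $2\rho_1\wedge\rho_2>0$, and $\omega_M$ is symplectic.

*The first Chern class.* Scaling the last two terms of (9) to zero preserves nondegeneracy. Together with Lemma 6.1, this shows that the horizontal bundle has determinant $\mathcal L_1\otimes\mathcal L_2$.

It remains to check that $[\Omega_k]=c_1(T^{\mathrm{vert}}E_k)$. Let $\Omega^0$ be obtained from $\Omega$ by replacing $\alpha$ with $(1-\chi)\alpha$ on all active blocks. It equals $\omega$ near each base block and each $Z_j^-$. So $(E,\Omega^0)$ is pulled back by a map $\Sigma\to S^2$ that collapses these subsurfaces to points.

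Over $S^2$, identity (6) holds by the computation in §5. The two maps $\Sigma\times\Sigma\to\Sigma\to S^2$ are constant on each removed region, so they extend to $X$. The form $\Omega_k$ differs from the corresponding pullback by an exact form. This proves the identity, and therefore
$$c_1(M)=c_1(T^{\mathrm{vert}}E_1)+c_1(T^{\mathrm{vert}}E_2)+c_1(\mathcal L_1)+c_1(\mathcal L_2)=[\omega_M].$$

*Topology.* The fibre $F\times F$ is simply connected, so $\pi_1(M)\cong G$ by Lemma 6.3. Write $e$ for the Euler characteristic. Each inserted piece raises $e$ by one, and $e(F)=8$. Hence
$$e(M)=64\,e(X)\ge64\,e(\Sigma)^2,$$
which tends to infinity with $m$. This proves Theorem B. ∎
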